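\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\HH}{H\!H}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\sEnd{\underline{\mathrm{End}}}
\def\sHom{\underline{\mathrm{Hom}}}
\def\Ext{\mathrm{Ext}}
\def\Ind{\mathrm{Ind}}
\def\Res{\mathrm{Res}}
\def\Im{\mathrm{Im}}
\def\supp{\mathrm{supp}}
\def\rk{\mathrm{rk}}
\def\ev{\mathrm{ev}}
\def\Fr{\mathrm{Fr}}
\def\cl{\mathrm{cl}}

\title{Stable equivalences of blocks, local Cartan matrices and numbers of simple modules}
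\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in odd characteristic $p$ every stable equivalence of Morita type
between blocks of finite groups matches the blocks of centralisers of
elementary abelian $p$-subgroups, in such a way that their Cartan matrices are
congruent over the $p$-th cyclotomic integers. Nothing is assumed about the
defect groups or about the source of the bimodule. We deduce the
Auslander--Reiten conjecture for stable equivalences of Morita type between
blocks with normal defect groups and, using Alperin's weight conjecture,
between all controlled blocks.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and $k$ an algebraically closed field of
characteristic $p$. Let $B$ and $B'$ be blocks of finite group algebras $kG$
and $kG'$, with nontrivial defect groups $D$ and $D'$. This paper asks how much
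of the local structure of $B$ is visible in its stable category. Linckelmann
and Rubio y Degrassi \cite{LR} use the Lie algebra $\HH^1(B)$, an invariant of
stable equivalences of Morita type, to recognise certain nilpotent blocks among
the blocks with one simple module. Whether the number $\ell(B)$ of isomorphism
classes of simple modules is itself such an invariant is the block case of the
Auslander--Reiten conjecture on stable equivalences; see \cite{ARS} and
\cite[Conjecture 2.5]{RoICM}. It is known for tame blocks \cite{ZZ} and special
biserial algebras \cite{AZ}, for instance.

The classical way to obtain local information from a stable equivalence is the
Brauer construction. It requires a bimodule with trivial or endopermutation
source (Brou\'e \cite{Br}, Puig \cite{Pu}). Our first result needs no such
hypothesis. An arbitrary equivalence does not act on $p$-subgroups, as the
automorphisms of $k(C_p\times C_p)$ show, so we index local blocks by points of
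a variety.

For an elementary abelian $p$-subgroup $E$ of $G$ put $V_E=E\otimes_{\Fp}k$.
Let $\widetilde V_G$ be the union of these spaces, glued along inclusions of
subgroups. Each $y\in\widetilde V_G$ lies in $V_E$ for a smallest subgroup
$E=E_y$, and the stabiliser of $y$ in $G$ is $C_G(E_y)$. Let $V(B)$ be the set
of $G$-conjugacy classes of pairs $(y,e)$ such that $y\neq0$ and $(E_y,e)$ is a
$B$-Brauer pair. The group $k^\times$ acts on $V(B)$ by scaling $y$. The
\emph{local block} at the class $v$ of $(y,e)$ is $\Lambda_v=kC_G(E_y)e$, and we
write $C_v$ for its Cartan matrix. Every $B$-Brauer pair with nontrivial
elementary abelian first component occurs in this way. Let $\zeta$ be a
primitive complex $p$-th root of unity.

\begin{Theorem}\label{local}
A stable equivalence of Morita type between $B$ and $B'$ induces a
$k^\times$-equivariant bijection $f\colon V(B)\to V(B')$ such that for every
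$v\in V(B)$ there is an invertible matrix $Q$ over $\Z[\zeta]$ with
$$C_v=\overline{Q}^{\,T}C_{f(v)}\,Q.$$
In particular, $\Lambda_v$ and $\Lambda_{f(v)}$ have the same number of simple
modules, the same elementary divisors of their Cartan matrices, and the same
defect.
\end{Theorem}

The second result passes from centralisers to normalisers. Consider chains
$\sigma=((E_0,e_0)<\dots<(E_n,e_n))$ of $B$-Brauer pairs in which all $E_i$ are
nontrivial and elementary abelian. Put $|\sigma|=n$, $r(\sigma)=\rk(E_0)$ and
$B_\sigma=kN_G(\sigma)e_n$. For an integer $j$ set
$$I_j(B)=\sum_\sigma(-1)^{|\sigma|}\,r(\sigma)\,\ell(B_\sigma),$$
where $\sigma$ runs over the $G$-conjugacy classes of chains for which
$kC_G(E_n)e_n$ has defect $j$. These are rank-weighted pieces of the
alternating sum of Kn\"orr and Robinson \cite{KR}.

\begin{Theorem}\label{chains}
If $B$ and $B'$ are stably equivalent of Morita type, then $I_j(B)=I_j(B')$ for
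all $j$, and $Z(D)$ and $Z(D')$ have the same rank.
\end{Theorem}

Put $Z=\Omega_1(Z(D))$ and $Z'=\Omega_1(Z(D'))$.

\begin{Theorem}\label{AR}
Suppose that $B$ and $B'$ are stably equivalent of Morita type, and that one of
the following holds.

\smallskip\noindent (i) $Z$ is normal in $G$ and $Z'$ is normal in $G'$. This
is the case if $B$ and $B'$ have normal defect groups.

\smallskip\noindent (ii) $Z$ and $Z'$ are strongly closed in the fusion systems
of $B$ and $B'$. This is the case if $B$ and $B'$ are controlled.

\smallskip\noindent Then $\ell(B)=\ell(B')$, and $B$ and $B'$ have the same
number of ordinary irreducible characters.
\end{Theorem}

Part (ii) uses the blockwise Alperin weight conjecture, for which we rely on
the recent preprint \cite{Op}. Theorems \ref{local}, \ref{chains} and
\ref{AR}~(i) are independent of it. There is no restriction on the rank,
exponent or nilpotency class of the defect groups. In the following
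consequences nothing is assumed about $B'$; we write $B_Z$ for $B_\sigma$ when
$\sigma$ consists of a single pair $(Z,e_Z)$ contained in a maximal pair
$(D,e_D)$.

\begin{Corollary}\label{onesided}
Suppose that $B$ and $B'$ are stably equivalent of Morita type.

\smallskip\noindent (i) If $Z(D)$ is cyclic, then so is $Z(D')$, and
$\ell(B_Z)=\ell(B'_{Z'})$.

\smallskip\noindent (ii) If all elements of order $p$ in $D$ are central, then
the same holds in $D'$, and (using \cite{Op}) $\ell(B)=\ell(B')$.
\end{Corollary}

We do not prove the Auslander--Reiten conjecture for all blocks; see Remark
\ref{rest} for what is missing.

The proofs replace the Brauer construction by the category of projective
modules with an endomorphism $s$ satisfying $s^p=0$. This category splits over
the points of $V(B)$, by an argument going back to Benson \cite{Be}. Each
summand carries two actions of $k^\times$, one from $G$ and one from $G'$. The
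main step is to conjugate them so that they commute on a quotient of Hochschild
cohomology. This produces a graded object, whose dimensions we evaluate at
$\zeta$. The use of algebraic tori to transport gradings is inspired by
Rouquier \cite{Ro}, and the evaluation at $\zeta$ is familiar from Khovanov's
work \cite{Kh}. Sums over commuting pairs, as in our proof of Theorem
\ref{chains}, were related to weights by Th\'evenaz \cite{Th}.

\section{Quoted results}

All modules are finitely generated. Put $R=k[s]/(s^p)$. For a symmetric algebra
$A$, let $\T(A)$ be the full subcategory of the stable module category of
$A\otimes R$ consisting of the modules which are projective over $A$. We write
its objects as pairs $X=(P,s)$. The space $\Hom_A(P,P')$ is an $R$-module on
which $s$ acts as $\delta\colon a\mapsto sa-as$, and
$$\widehat{\Ext}{}^*(X,X')=\widehat H^*(R,\Hom_A(P,P')).$$
In degree $0$ this is $\sHom(X,X')=\ker(\delta)/\Im(\delta^{p-1})$, and in
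degree $1$ it is $\ker(\delta^{p-1})/\Im(\delta)$.

The algebra $\HH^*(R)$ is free over $R$ on the classes $u^n$ and
$\varepsilon u^n$, $n\geq0$. Here $\varepsilon$ is the class of $d/ds$, and $u$
is the class of the extension $k[s]/(s^{2p})\to R$. We have $\varepsilon^2=0$,
and $u$ acts on $\widehat H^*(R,-)$ as the periodicity isomorphism. Hence every
$\xi\in\HH^{2n}(A)$ gives a natural endomorphism
$$\alpha(\xi)=\xi u^{-n}$$
of the identity functor of $\T(A)$. This defines algebra homomorphisms
$\alpha_X\colon\HH^{\ev}(A)\to Z(\sEnd(X))$. For $t\in Z(A)$, the map
$\alpha(t)$ is multiplication by $t$.

Recall that $\HH^*(kG)=H^*(G,kG)$ is a finite module over the finitely
generated algebra $H^{\ev}(G,k)$. For elementary abelian $E$ choose a linear
map $y\mapsto t_y$ from $V_E$ to $J(kE)$ which lifts the canonical isomorphism
$V_E\cong J(kE)/J(kE)^2$. Then $t_y^p=0$. For $X\in\T(kG)$ let $\supp(X)$ be
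the set of $y\in\widetilde V_G$ such that $X$ is not free as an $R$-module with
generator acting as $s-t_y$.

\begin{Theorem}[Quillen \cite{Qu}, Avrunin and Scott \cite{AS}]\label{support}
The $G$-orbits on $\widetilde V_G$ can be identified with the maximal ideals of
$H^{\ev}(G,k)$, compatibly with restriction to subgroups, so that the following
holds. For $X\in\T(kG)$, the maximal ideals containing the kernel of
$\alpha_X$ on $H^{\ev}(G,k)$ are the orbits in $\supp(X)$. The origin
corresponds to the ideal generated by the classes of positive degree.
\end{Theorem}

This is the comparison of rank varieties and cohomological varieties for
$k(G\times C_p)\cong kG\otimes R$, read on the affine chart $u=1$; see also
\cite[Chapter 5]{BeII}. It shows that $\supp(X)$ is finite, is independent of
the choice of the $t_y$, and is empty only if $X\cong0$. Splitting the
idempotents in the image of $\alpha_X$ gives an orthogonal decomposition of
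$\T(kG)$ into the subcategories $\T_y(kG)$ of objects supported on the orbit of
$y$. We write $X_y$ for the component of $X$ in $\T_y(kG)$.

\begin{Theorem}[see \cite{KLZ}, \cite{Pan}]\label{HHiso}
Let $M$ be a $B'$-$B$-bimodule inducing a stable equivalence of Morita type.
For $n>0$ there is an isomorphism $\xi\mapsto\xi'$ from $\HH^n(B)$ to
$\HH^n(B')$ such that $M\otimes_B\xi=\xi'\otimes_{B'}M$ in
$\Ext^n_{B'\otimes B^{\mathrm{op}}}(M,M)$. Moreover,
$\dim_kZ(B)-\ell(B)=\dim_kZ(B')-\ell(B')$.
\end{Theorem}

\begin{Theorem}[{\cite[2.2.7, 6.4.1]{Sp}}]\label{tori}
Let $\nu,\nu'\colon k^\times\to GL_n(k)$ be homomorphisms of algebraic groups.
The abstract group generated by their images is closed and connected. Hence it
contains an element $\gamma$ such that $\gamma\nu'\gamma^{-1}$ commutes with
$\nu$.
\end{Theorem}

The last quoted result is needed only for \ref{AR}~(ii) and
\ref{onesided}~(ii).

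\begin{Theorem}[\cite{Op}]\label{AWC}
For every block of a finite group, the number of simple modules equals the
number of conjugacy classes of weights.
\end{Theorem}

\begin{Corollary}\label{closed}
Let $b$ be a block of $kN$, where $N$ is a finite group, with maximal Brauer
pair $(D,e_D)$ and fusion system $\F$. Let $(Z,e_Z)\leq(D,e_D)$, with $Z$
abelian and strongly closed in $\F$. Then
$\ell(kNb)=\ell(kN_N(Z,e_Z)e_Z)$.
\end{Corollary}

\begin{proof}
The subgroup $Z$ is normal in $\F$, so both blocks have fusion system $\F$. The
weights of $b$ are counted, over the classes of $\F$-centric $\F$-radical
subgroups $P$, by the projective simple modules of $N_N(P,e_P)/P$ which belong
to $e_P$. Each such $P$ contains $Z$, and so $N_N(P,e_P)\leq N_N(Z,e_Z)$. (See
\cite[\S I.4, \S IV.5]{AKO} for these facts.) Thus the two blocks have the same
number of weights.
\end{proof}

\section{Auxiliary results}

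We begin by describing the summands of $\T(kG)$ in terms of centralisers. Part
(i) of the next lemma is a version of the equivalence in \cite{Be}.

\begin{Lemma}\label{induction}
Let $0\neq y\in\widetilde V_G$ and $L=C_G(E_y)$. Let
$\beta\colon\HH^*(kG)\to\HH^*(kL)$ be restriction to $L$ followed by the map
induced by the projection $kG\to kL$. Let $X\in\T_y(kL)$.

\smallskip\noindent (i) Induction is an equivalence $\T_y(kL)\to\T_y(kG)$, with
inverse $(\Res(-))_y$.

\smallskip\noindent (ii) For $\xi\in\HH^{\ev}(kG)$ we have
$\alpha_{\Ind X}(\xi)=\Ind\,\alpha_X(\beta(\xi))$.

\smallskip\noindent (iii) For $\eta\in\HH^{\ev}(kL)$ there is
$\xi\in\HH^{\ev}(kG)$, with zero component in degree $0$, such that
$\alpha_{\Ind X}(\xi)=\Ind\,\alpha_X(\eta)$.
\end{Lemma}

\begin{proof}
Since $H^*(G,k)$ acts on $\Ind X$ through restriction to $L$, the object
$\Ind X$ lies in $\T_y(kG)$. Write $\Res\Ind X=X\oplus X'$ by Mackey's formula,
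and let $\iota$ and $\pi$ be the inclusion of and the projection onto $X$. On
restriction to $E=E_y$, the module $X'$ is a sum of modules induced from the
restriction of $g\otimes X$ to $E\cap gLg^{-1}$, with $g\notin L$. If this
intersection is a proper subgroup $F$ of $E$, the support of the summand lies in
$V_F$. Otherwise it lies in $\{gy\}$. In both cases it does not contain $y$.
Hence $X'_y=0$, and induction is fully faithful by adjunction. On endomorphisms
its inverse is $a\mapsto\pi a\iota$.

Let $U\in\T_y(kG)$. The counit $\Ind((\Res U)_y)\to U$ becomes an isomorphism
under $(\Res(-))_y$. So its cone lies in $\T_y(kG)$ and does not have $y$ in
its support. The cone is therefore zero, which proves (i).

For $g\in G$, the map $\pi g\iota$ is the action of $g$ on $X$ if $g\in L$, and
is zero otherwise. This gives (ii).

The support of $\Res\Ind X$ does not contain $0$. So there is
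$\kappa\in H^{\ev}(L,k)$, with zero component in degree $0$, such that
$\alpha_{\Res\Ind X}(\kappa)=\iota\pi$. Let $\xi$ be the corestriction to $G$
of $\kappa\eta\in H^{\ev}(L,kG)$. Corestriction commutes with $u$ and with the
map of coefficients $kG\to\End_k(\Ind X)$. Hence $\alpha_{\Ind X}(\xi)$ is the
relative trace from $L$ to $G$ of $\iota\,\alpha_X(\eta)\,\pi$, which is
$\Ind\,\alpha_X(\eta)$.
\end{proof}

In degree $0$, the map $\beta$ is the Brauer homomorphism. So \ref{induction}
gives an orthogonal decomposition
$$\T(B)=\T_0(B)\oplus\T^\times(B),\qquad
\T^\times(B)=\bigoplus_{v\in V(B)}\T_v(B),$$
and equivalences $\T_v(B)\simeq\T_y(\Lambda_v)$, where $v$ is the class of
$(y,e)$.

\begin{Lemma}\label{generator}
Let $\Lambda=\Lambda_v$, and let $t$ be the image of $t_y\in kE_y$ in
$Z(\Lambda)$.

\smallskip\noindent (i) If $P$ is a projective $\Lambda$-module, then $(P,t)$
lies in $\T_y(\Lambda)$. The object $Y=(\Lambda,t)$ satisfies
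$\sEnd(Y)=\Lambda^{\mathrm{op}}$.

\smallskip\noindent (ii) The category $\T_y(\Lambda)$ is not the orthogonal sum
of two nonzero subcategories.

\smallskip\noindent (iii) If $(P,s)\in\T_y(\Lambda)$ and $\tau\in k$, then
$(P,t+\tau(s-t))\in\T_y(\Lambda)$.
\end{Lemma}

\begin{proof}
Any $y_1\in\widetilde V_L$ lies in a common space $V_E$ with $y$, because $E_y$
is central in $L$. The element $t_y-t_{y_1}$ acts freely on $kL$ unless
$y_1=y$. This proves the first part of (i), and the second holds because
$\delta=0$ on $\End_\Lambda(\Lambda)$. If $X=(P,s)$ is nonzero in
$\T_y(\Lambda)$, then $s-t$ does not act freely on $P$, which means that
$\sHom(Y,X)\neq0$. Since $\sEnd(Y)$ is an indecomposable algebra, (ii) follows.
For $\tau\neq0$ we have
$$t+\tau(s-t)-t_{y_1}=\tau\,(s-t_{y+(y_1-y)/\tau}),$$
which acts freely unless $y_1=y$. With (i) this proves (iii).
\end{proof}

Call $X=(P,s)\in\T(A)$ \emph{pure} if the $R$-module $\End_A(P)$ is the sum of
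a trivial module and a free module. The class $\varepsilon$ acts as the natural
map $\ker(\delta)/\Im(\delta^{p-1})\to\ker(\delta^{p-1})/\Im(\delta)$. Checking
on Jordan blocks, we see that $X$ is pure if and only if $\varepsilon$ acts
injectively on $\sEnd(X)$. So purity is preserved by the equivalences in
\ref{induction} and in the next lemma, which commute with $\varepsilon$. The
object $Y$ is pure.

\begin{Lemma}\label{Phi}
Let $M$ be a $B'$-$B$-bimodule inducing a stable equivalence of Morita type.
For $X\in\T^\times(B)$ let $\Phi(X)$ be the component of $M\otimes_BX$ in
$\T^\times(B')$. Then $\Phi$ is an equivalence. It commutes with the natural
endomorphism $s$, and $\Phi(\alpha_X(\xi))=\alpha_{\Phi(X)}(\xi')$ for
$\xi\in\HH^{2n}(B)$, $n>0$. There is a $k^\times$-equivariant bijection
$f\colon V(B)\to V(B')$ such that $\Phi(\T_v(B))=\T_{f(v)}(B')$.
\end{Lemma}

\begin{proof}
The functor $M\otimes_B-$ maps $\T(B)$ to $\T(B')$ and commutes with $s$ and
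$u$. By \ref{HHiso} it sends $\alpha_X(\xi)$ to $\alpha_{M\otimes_BX}(\xi')$.
Since $\HH^{\ev}(kG)$ is finite over $H^{\ev}(G,k)$, an object $X$ lies in
$\T_0(B)$ if and only if $\alpha_X(\xi)$ is nilpotent for all homogeneous $\xi$
of positive even degree. Hence $M\otimes_B-$ maps $\T_0(B)$ to $\T_0(B')$, and
similarly for an inverse bimodule. If $U$ is a projective $B$-$B$-bimodule,
then classes of positive degree act as zero on $U\otimes_BX$, so
$U\otimes_BX\in\T_0(B)$. Thus we get inverse equivalences between
$\T(B)/\T_0(B)$ and $\T(B')/\T_0(B')$, and $\Phi$ is an equivalence.

By \ref{generator}~(ii), $\Phi$ matches the summands $\T_v$. It commutes with
the scaling $(P,s)\mapsto(P,\lambda s)$, which maps $\T_v$ to $\T_{\lambda v}$.
\end{proof}

A self-equivalence $\gamma$ of a category acts on the natural endomorphisms $c$
of the identity functor by $(\gamma^*c)_X=\gamma^{-1}(c_{\gamma X})$.

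\begin{Lemma}\label{weights}
Let $A$ be a symmetric algebra and let $t\in Z(A)$ with $t^p=0$. For
$\tau\in k^\times$ put $\nu(\tau)(P,s)=(P,t+\tau(s-t))$. Let $\fa$ be the
algebra of natural endomorphisms $\alpha(\xi)$, $\xi\in\HH^{\ev}(A)$,
restricted to the pure objects of $\T(A)$. Then $\nu(\tau)$ preserves purity
and preserves $\fa$. The resulting action of $k^\times$ on $\fa$ is a direct
sum of characters $\tau\mapsto\tau^{pn}$, $n\in\Z$.
\end{Lemma}

\begin{proof}
The functor $\nu(\tau)$ is the conjugate of the scaling $s\mapsto\tau s$ by the
automorphism $\Sigma\colon s\mapsto s+t$ of $A\otimes R$. Both of these change
$\delta$ only by a nonzero scalar, so they preserve purity. The scaling fixes
$\HH^*(A)$ and multiplies $u$ by $\tau^{\pm p}$. So it acts on $\fa$ as stated.
It remains to show that $\Sigma^{\pm1}$ preserves $\fa$. Replacing $t$ by $-t$,
it is enough to treat $\Sigma$.

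The automorphism $\Sigma$ lifts to an automorphism of $A\otimes k[s]/(s^{2p})$
fixing $s^p$, and hence it fixes $u$. The derivation $\partial=d/ds$ of
$A\otimes R$ acts on $\HH^*(A\otimes R)=\HH^*(A)\otimes\HH^*(R)$ as a
derivation. It annihilates $\HH^*(A)$, $\varepsilon$ and $u$, and sends $s$ to
$1$. Its kernel is therefore generated by $\HH^*(A)$, $\varepsilon$ and $u$. As
$\Sigma$ commutes with $\partial$, it preserves this kernel. Thus for
$\xi\in\HH^{2n}(A)$ we have
$$\Sigma(\xi)=\sum_{i=0}^n\xi_iu^{n-i}+\varepsilon\eta,$$
with $\xi_i\in\HH^{2i}(A)$ and $\eta$ of odd degree. If $X$ is pure, then every
element of odd degree in $\widehat{\Ext}{}^*(X,X)$ is a multiple of
$\varepsilon$. So $\varepsilon\eta$ acts as zero on $X$, and $\Sigma$ sends
$\alpha(\xi)$ to $\sum_i\alpha(\xi_i)\in\fa$.
\end{proof}

\begin{Lemma}\label{Cartan}
Let $A$ be a symmetric algebra with Cartan matrix $C$. Let $T=(P,d)\in\T(A)$ be
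pure, and suppose that the endomorphism $d$ is zero in $\Gamma=\sEnd(T)$. Then
the Cartan matrix of $\Gamma$ has the form $\overline Q^{\,T}CQ$ for a
rectangular matrix $Q$ over $\Z[\zeta]$.
\end{Lemma}

\begin{proof}
Put $\mathcal E=\End_A(P)$, so that $\delta=[d,-]$. By hypothesis
$d=\delta^{p-1}(g)$ for some $g\in\mathcal E$. Put $h=-\delta^{p-2}(g)$. Then
$[h,d]=d$. Let $P_\lambda$ and $\mathcal E_\lambda$, for $\lambda\in k$, be the
generalised eigenspaces of $h$ and of $[h,-]$. Each $P_\lambda$ is a projective
$A$-module, and $\delta$ maps $\mathcal E_\lambda$ to
$\mathcal E_{\lambda+1}$. Hence $\Gamma=\ker(\delta)/\Im(\delta^{p-1})$ is
graded by $k$.

We claim that $\Gamma$ lies in degree $0$. Let $a\in\ker(\delta)$. Then
$$[h,a]=-\delta^{p-2}([g,a]),\qquad\delta^{p-1}([g,a])=[d,a]=0.$$
By purity, $\ker(\delta^{p-1})=\ker(\delta)+\Im(\delta)$. Since $p\geq3$, it
follows that $[h,a]\in\Im(\delta^{p-1})$. So $[h,-]$ is zero on $\Gamma$, as
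claimed.

Consequently $\ker(\delta)\cap\mathcal E_0$ maps onto $\Gamma$. Choose
idempotents $f_i$ in this algebra which lift representatives of the conjugacy
classes of primitive idempotents of $\Gamma$. The graded $R$-module
$f_i\mathcal Ef_j$ is a sum of graded Jordan blocks of sizes $1$ and $p$. The
blocks of size $1$ lie in degree $0$, and their number is the Cartan invariant
$c_{ij}=\dim_k(f_i\Gamma f_j)$.

Choose a homomorphism $\psi\colon(k,+)\to\langle\zeta\rangle$ with
$\psi(1)=\zeta$. A block of size $p$ contributes a multiple of
$1+\zeta+\dots+\zeta^{p-1}=0$ to the first sum below. Therefore
$$c_{ij}=\sum_\lambda\psi(\lambda)\dim_k(f_i\mathcal E_\lambda f_j)
=\sum_{\lambda,\mu}\overline{\psi(\mu)}\,\psi(\lambda)
\dim_k\Hom_A(f_jP_\mu,f_iP_\lambda).$$
Let the $i$-th column of $Q$ be $\sum_\lambda\psi(\lambda)[f_iP_\lambda]$,
written in the basis of indecomposable projective $A$-modules. The last sum is
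the $(j,i)$-entry of $\overline Q^{\,T}CQ$. The result follows, with the
convention that the $(j,i)$-entry of the Cartan matrix of $\Gamma$ is
$\dim_k(f_i\Gamma f_j)$.
\end{proof}

\section{Proof of Theorem \ref{local}}

Let $f$ be the bijection from \ref{Phi}. Fix $v\in V(B)$, represented by
$(y,e)$, and let $(y',e')$ represent $f(v)$. Put $\Lambda=\Lambda_v$ and
$\Lambda'=\Lambda_{f(v)}$, and let $t\in Z(\Lambda)$ and $t'\in Z(\Lambda')$ be
as in \ref{generator}. Use the equivalences
$$\T_y(\Lambda)\simeq\T_v(B)\simeq\T_{f(v)}(B')\simeq\T_{y'}(\Lambda')$$
to regard these as one category $\T$. The natural endomorphism $s$ and the
notion of purity are the same in all four descriptions. By
\ref{generator}~(iii), the functors in \ref{weights} for $(\Lambda,t)$ and for
$(\Lambda',t')$ give two actions $\nu$ and $\nu'$ of $k^\times$ on $\T$. We
will use them to move $Y=(\Lambda,t)$ to an object on which $s-t'$ is zero.

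Let $\mathcal N$ be the algebra of natural endomorphisms of the identity
functor on the pure objects of $\T$. Give it the topology of pointwise
convergence: $c$ lies in the closure of a subset if, on each finite set of pure
objects, it agrees with some element of that subset. The functors $\nu(\tau)$
and $\nu'(\tau)$ act on $\mathcal N$ by continuous automorphisms.

Let $\fa$ and $\fa'$ be the images of $\HH^{\ev}(\Lambda)$ and
$\HH^{\ev}(\Lambda')$ in $\mathcal N$. Apply \ref{induction}~(ii) and (iii) to
finite direct sums of pure objects. This shows that $\fa$ has the same closure
as the image of the part of positive degree in $\HH^{\ev}(B)$. The same holds
for $\fa'$ and $B'$. Hence, by \ref{Phi}, the algebras $\fa$ and $\fa'$ have
the same closure $\hat\fa$.

Every element of $\fa$ is defined on all of $\T$. By \ref{generator}~(ii) it
has a single eigenvalue, which is the same on all objects. The elements of
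$\hat\fa$ inherit this property. So $\hat\fa=k\oplus\hat\fm$, where $\hat\fm$
consists of the elements which are nilpotent on every pure object. The ideal
$\fm=\fa\cap\hat\fm$ of $\fa$ is dense in $\hat\fm$. Choose $n$ with
$J(\Lambda)^n=0$, and let $I$ be the closure of $\hat\fm^n$. All elements of
$I$ are zero on $Y$.

The space $\fa/\fm^n$ is finite-dimensional, because $\fa$ is finitely
generated. So $\fa+I$ is the sum of a closed subspace and a finite-dimensional
subspace. It is therefore closed, and equals $\hat\fa$. Thus $\hat\fa/I$ is a
finite-dimensional quotient of $\fa$, and in the same way a quotient of $\fa'$.
By \ref{weights}, both $\nu$ and $\nu'$ preserve $\hat\fa$. Hence they preserve
$\hat\fm$ and $I$, and they act algebraically on $\hat\fa/I$ with all weights
divisible by $p$.

Adjoin a formal symbol $\mathbf s$, and extend the two actions to
$\hat\fa\oplus k\mathbf s$ by
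$$\nu(\tau)^*\mathbf s=t+\tau(\mathbf s-t),\qquad
\nu'(\tau)^*\mathbf s=t'+\tau(\mathbf s-t').$$
These are actions, since $\nu$ fixes $t$ and $\nu'$ fixes $t'$. The map
$\hat\fa\oplus k\mathbf s\to\mathcal N$ sending $\mathbf s$ to $s$ commutes
with both of them. Consider the finite-dimensional space
$$\mathcal U=\hat\fa/I\oplus k\mathbf s.$$
As $1$ is not divisible by $p$, the weight space of weight $1$ in $\mathcal U$
is the line $k(\mathbf s-t)$ for $\nu$, and the line $k(\mathbf s-t')$ for
$\nu'$.

By \ref{tori} there is a finite composite $\gamma$ of functors $\nu(\tau)$ and
$\nu'(\tau)$ such that the conjugate $\nu''$ of $\nu'$ by $\gamma^*$ commutes
with $\nu$ on $\mathcal U$. Then $\nu''$ preserves the line $k(\mathbf s-t)$.
This line maps isomorphically onto $\mathcal U/(\hat\fa/I)$, where $\nu''$ has
weight $1$. So it is the weight space of weight $1$ for $\nu''$. That weight
space is also spanned by $\gamma^*(\mathbf s-t')$. Hence
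$$\gamma^*(\mathbf s-t')\in k(\mathbf s-t)+I.$$
Both $s-t$ and $I$ are zero on $Y$. It follows that $s-t'$ is zero on
$\gamma(Y)$.

Write $\gamma(Y)=(P,s)$ as an object of $\T_{y'}(\Lambda')$, and put
$T=(P,s-t')$. Replacing $s$ by $s-t'$ does not change $\delta$. So $T$ is pure
and $\sEnd(T)\cong\sEnd(Y)=\Lambda^{\mathrm{op}}$. Lemma \ref{Cartan} now gives
$C_v=\overline Q^{\,T}C_{f(v)}Q$ for some matrix $Q$ over $\Z[\zeta]$. By
symmetry, $C_{f(v)}=\overline{Q'}^{\,T}C_vQ'$ for some $Q'$.

Cartan matrices of blocks are nonsingular, so $C_v$ and $C_{f(v)}$ have the
same size. Taking determinants gives $|\det Q|^2|\det Q'|^2=1$, and so $Q$ is
invertible over $\Z[\zeta]$. The cokernels of $C_v$ and $C_{f(v)}$ thus become
isomorphic after tensoring with the free abelian group $\Z[\zeta]$, and hence
they are isomorphic. The largest elementary divisor of the Cartan matrix of a
block is the order of a defect group. This proves Theorem \ref{local}.

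\section{Proofs of Theorems \ref{chains} and \ref{AR}}

We may assume that $k=\overline{\mathbb F}_p$. Indeed, the existence of a
stable equivalence of Morita type with bimodules of given dimensions amounts to
the solvability of finitely many polynomial equations over
$\overline{\mathbb F}_p$. So the Nullstellensatz applies, and the numbers in
question do not depend on $k$.

Choose a finite field $\mathbb F_{q_0}$ over which $M$ is defined and which
contains all roots of unity in $k$ of order dividing $|G||G'|$. Let $q$ be a
power of $q_0$, and let $\Fr$ be the $q$-power Frobenius map. It acts on
$\widetilde V_G$, and on modules by twisting. It fixes the blocks and simple
modules of all subgroups of $G$ and $G'$.

Let $\cS(B)$ be the set of $G$-conjugacy classes of triples $(y,e,S)$, where
$(y,e)$ represents a point $v$ of $V(B)$ and $S$ is an isomorphism class of
simple $\Lambda_v$-modules. The fibre $\cS_v$ over $v$ has $\ell(\Lambda_v)$
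elements. The group $k^\times$ and the map $\Fr$ act on $\cS(B)$ through their
actions on $y$.

\begin{Lemma}\label{permutation}
There is an isomorphism $\theta\colon\Fp\cS(B)\to\Fp\cS(B')$ which maps
$\Fp\cS_v$ onto $\Fp\cS_{f(v)}$ and commutes with $k^\times$ and with $\Fr$.
\end{Lemma}

\begin{proof}
Keep the notation of the previous section. For $X=(P,s)\in\T_y(\Lambda)$ put
$$\cl(X)=\sum_S\dim_k\Hom_\Lambda(P,S)\cdot(y,e,S)\in\Fp\cS_v.$$
This is zero if $X$ is a projective $\Lambda\otimes R$-module, so it depends
only on the stable isomorphism class of $X$. We obtain an additive surjection
$\cl$ from the objects of $\T^\times(B)$ to $\Fp\cS(B)$. It commutes with the
scaling of $s$ and with Frobenius twists, and so does $\Phi$. It suffices to
show that $\cl(\Phi(X))=\cl(\Phi(P,t))$. For then $\cl\circ\Phi=\theta\circ\cl$
for a unique linear map $\theta$, and the same argument for $\Phi^{-1}$ shows
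that $\theta$ is invertible.

Put $X_\tau=(P,t+\tau(s-t))$ for $\tau\in k$. Put $L'=C_{G'}(E_{y'})$ and
$U_\tau=\Res^{G'}_{L'}(M\otimes_B\Ind X_\tau)$. By \ref{generator}~(iii) and
\ref{Phi}, the support of $U_\tau$ lies in the finite set $\{0\}\cup G'y'$.
Moreover, $(U_\tau)_{y'}$ is the object of $\T_{y'}(\Lambda')$ corresponding to
$\Phi(X_\tau)$. Choose $\kappa\in H^{\ev}(L',k)$ with value $1$ at $y'$ and
value $0$ at the other points of this set which lie in $\widetilde V_{L'}$.

Let $S'$ be a simple $\Lambda'$-module. Consider the trace of a representative
of $\alpha_{U_\tau}(\kappa)$ on the $R$-module $\Hom_{kL'}(U_\tau,S')$. An
$R$-endomorphism which factors through a free module has trace zero. Since the
trace commutes with $p$-th powers, a stably nilpotent $R$-endomorphism also has
trace zero. So our trace equals $\dim_k\Hom_{kL'}((U_\tau)_{y'},S')$ modulo
$p$, which is the coefficient of $(y',e',S')$ in $\cl(\Phi(X_\tau))$.

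The $U_\tau$ are the specialisations of one module over
$k[\tau]\otimes kL'\otimes R$, which is projective over $k[\tau]\otimes kL'$.
The definition of $\alpha(\kappa)$ applies equally over $k[\tau]$. Hence the
trace is a polynomial function of $\tau$. It takes its values in $\Fp$, so it
is constant. Comparing $\tau=1$ with $\tau=0$ gives the claim.
\end{proof}

Let $A$ be an abelian group acting on a finite set $\Omega$, and let $\bar A$
be its image in the symmetric group of $\Omega$. Define $\varphi(A,\Omega)$ to
be the number of fixed points of $A$ if the $p'$-part of $\bar A$ is cyclic,
and to be $0$ otherwise. This number depends only on the module $\Fp\Omega$. In
the first case it is the value, at a generator of $\bar A_{p'}$, of the Brauer
character of the Brauer quotient of $\Fp\Omega$ at $\bar A_p$. Put
$$N_j(B,q)=\sum_v\ \sum_\lambda\varphi(\langle\lambda,\Fr\rangle,\cS_v).$$
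Here $v$ runs over the $\Fr$-fixed points of $V(B)$ whose local block has
defect $j$, and $\lambda$ runs over the stabiliser of $v$ in $k^\times$.
Theorem \ref{local} and Lemma \ref{permutation} show that
$N_j(B,q)=N_j(B',q)$ for all powers $q$ of $q_0$.

\begin{Lemma}\label{count}
The function $q\mapsto N_j(B,q)/(q-1)$ is a polynomial whose value at $1$ is
$I_j(B)$.
\end{Lemma}

\begin{proof}
Fix a $B$-Brauer pair $(E,e)$ with $E$ nontrivial and elementary abelian. We
compare the contribution of the points $(y,e)$ with $E_y=E$ to that of the
chains ending in $(E,e)$. Put $W=N_G(E,e)/C_G(E)$. It acts freely on
$V_E^\circ=\{y\mid E_y=E\}$, and the points in question are its orbits. Let
$\Omega$ be the $W$-set of isomorphism classes of simple $kC_G(E)e$-modules.
Below, $(a,c)$ runs over the pairs of commuting elements of $W$ with $a$ of
order prime to $p$.

Suppose that the orbit of $y\in V_E^\circ$ is fixed by $\Fr$ and by $\lambda$.
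Then $\Fr(y)=cy$ and $\lambda y=ay$ for unique $a,c\in W$. The element $a$ has
the same order as $\lambda$. So $\lambda\in\mathbb F_q$, and it follows that
$a$ and $c$ commute. Hence the contribution to $N_j(B,q)$ is
$$\frac1{|W|}\sum_{(a,c)}\varphi(\langle a,c\rangle,\Omega)\,n_{a,c}(q),$$
where $n_{a,c}(q)$ is the number of eigenvectors $y\in V_E^\circ$ of $a$ with
$\Fr(y)=cy$.

Put $A=\langle a,c\rangle$. If $y\in V_E$ is an eigenvector of $a$ with
$\Fr(y)=cy$, then $E_y$ is $A$-stable. Let $F$ be an $A$-stable subgroup of
$E$. The map $c^{-1}\Fr$ is a semilinear bijection of each eigenspace of $a$ on
$V_F$. So the number of such nonzero vectors in $V_F$ is $\sum_i(q^{m_i}-1)$,
where the $m_i$ are the dimensions of these eigenspaces. Their sum is
$\rk(F)$. Let $\mu_A$ be the M\"obius function of the lattice of $A$-stable
subgroups of $E$. By M\"obius inversion, $n_{a,c}(q)/(q-1)$ is a polynomial
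whose value at $1$ is
$$\chi(a,c)=\sum_F\mu_A(F,E)\,\rk(F)=\sum_\sigma(-1)^{|\sigma|}r(\sigma).$$
In the last sum, $\sigma$ runs over the $A$-fixed chains ending in $(E,e)$.

We claim that $\chi(a,c)=0$ if $A_{p'}$ is not cyclic. In that case the
faithful $A_{p'}$-module $E$ is not homogeneous. So $E=E_1\times E_2$ with
nontrivial $A$-stable factors which have no common $A_{p'}$-constituent. The
lattice is then the product of the lattices for $E_1$ and $E_2$. The M\"obius
function is multiplicative, the rank is additive, and
$\sum_{F_i}\mu_A(F_i,E_i)=0$ for $i=1,2$. This proves the claim.

Now consider the chains. For $S\in\Omega$, let $\omega_S$ be the $2$-cocycle of
the stabiliser $W_S$ given by Clifford theory. Put
$$\omega(a,c)=\sum_{S\in\Omega^A}\omega_S(a,c)\,\omega_S(c,a)^{-1},$$
where the summands are lifted to complex roots of unity of order prime to $p$.
Let $W_\sigma$ be the stabiliser in $W$ of a chain $\sigma$ ending in $(E,e)$.
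By Clifford theory, $\ell(B_\sigma)$ is the sum, over the $W_\sigma$-orbits on
$\Omega$, of the numbers of $\omega_S$-regular $p$-regular classes of
$W_\sigma\cap W_S$. For fixed $a$, the map
$c\mapsto\omega_S(a,c)\omega_S(c,a)^{-1}$ is a character of the centraliser of
$a$ in this group. It is trivial exactly when $a$ is $\omega_S$-regular. Hence
$$\ell(B_\sigma)=\frac1{|W_\sigma|}
\sum_{(a,c)\in W_\sigma\times W_\sigma}\omega(a,c).$$
The contribution of our chains to $I_j(B)$ is therefore
$$\frac1{|W|}\sum_{(a,c)}\omega(a,c)\,\chi(a,c).$$
If $\chi(a,c)\neq0$, then $A_{p'}$ is cyclic. So every alternating bicharacter
of $A$ with values in $k^\times$ is trivial, and
$\omega(a,c)=|\Omega^A|=\varphi(A,\Omega)$. Thus the two contributions agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chains}]
Lemma \ref{count} and the equalities $N_j(B,q)=N_j(B',q)$ give
$I_j(B)=I_j(B')$.

The largest defect of a local block of $B$ is the defect $d$ of $B$. By Theorem
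\ref{local}, $B'$ also has defect $d$. The block $kC_G(E)e$ has defect $d$ if
and only if $(E,e)$ is conjugate to a subpair of $(Z,e_Z)$. The number of
$\Fr$-fixed points $(y,e)$ with $E_y=E$ is $|W|^{-1}\sum_cn_{1,c}(q)$, which is
a monic polynomial in $q$ of degree $\rk(E)$. So the number of $\Fr$-fixed
points of $V(B)$ with local defect $d$ is a polynomial of degree $\rk(Z)$. The
bijection $f$ commutes with $\Fr$ and preserves local defects. Hence
$\rk(Z)=\rk(Z')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AR}]
Let $\F$ be the fusion system of $B$ defined by $(D,e_D)$. The sum $I_d(B)$
runs over the $\F$-conjugacy classes of chains of nontrivial subgroups of $Z$.
Since $Z$ is central in $D$, every $\F$-isomorphism between subgroups of $Z$
extends to an $\F$-automorphism of $D$, and this preserves $Z$. For a chain
$\sigma$ not ending in $Z$, let $\sigma^+$ be the chain obtained by appending
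$Z$. Then $\sigma\mapsto\sigma^+$ induces a bijection from the classes of
chains not ending in $Z$ to the classes of chains of positive length ending in
$Z$. It preserves $r(\sigma)$. Hence
$$I_d(B)=\rk(Z)\,\ell(B_Z)+\sum_\sigma(-1)^{|\sigma|}r(\sigma)
\bigl(\ell(B_\sigma)-\ell(B_{\sigma^+})\bigr),$$
where $\sigma$ runs over the classes of chains not ending in $Z$.

Let $\sigma$ be such a chain, with last term $E$, and put $N=N_G(\sigma)$. For
$E\leq P\leq D$ we have $C_N(P)=C_G(P)$. So $(D,e_D)$ is a maximal Brauer pair
of $B_\sigma$, it contains $(Z,e_Z)$, and the fusion system of $B_\sigma$ is a
subsystem of $\F$. Moreover, $B_{\sigma^+}=kN_N(Z,e_Z)e_Z$.

In case (i), $Z$ is normal in $N$. The block idempotent of $B_\sigma$ is then
the sum of the $N$-conjugates of $e_Z$, and so $B_\sigma$ is Morita equivalent
to $B_{\sigma^+}$. Likewise $B$ is Morita equivalent to $B_Z$. In case (ii),
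$Z$ is strongly closed in the fusion system of $B_\sigma$, and \ref{closed}
gives $\ell(B_\sigma)=\ell(B_{\sigma^+})$ and $\ell(B)=\ell(B_Z)$. In both
cases
$$I_d(B)=\rk(Z)\,\ell(B),$$
and the same holds for $B'$. Theorem \ref{chains} now yields
$\ell(B)=\ell(B')$. The statement on ordinary characters follows from
\ref{HHiso}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{onesided}]
If $Z(D)$ is cyclic, then so is $Z(D')$ by Theorem \ref{chains}. The sums
$I_d(B)$ and $I_d(B')$ then reduce to $\ell(B_Z)$ and $\ell(B'_{Z'})$. This
proves (i).

In (ii), all local blocks of $B$ have defect $d$. By Theorem \ref{local} the
same is true for $B'$. So every elementary abelian subgroup of $D'$ is
conjugate, in the fusion system of $B'$, to a subgroup of $Z'$. Applying this
to $\langle Z',x\rangle$, with $x\in D'$ of order $p$, shows that $x\in Z'$.
Thus $Z$ and $Z'$ contain all elements of order $p$ in $D$ and $D'$. They are
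therefore strongly closed, and Theorem \ref{AR} applies.
\end{proof}

\begin{Remark}\label{rest}
The hypothesis that $p$ is odd is used in Lemmas \ref{weights} and
\ref{Cartan}. For an arbitrary block, the weight conjecture expresses
$\ell(B)$ as $\sum_\sigma(-1)^{|\sigma|}\ell(B_\sigma)$, as in \cite{KR}. So
the Auslander--Reiten conjecture for all blocks in odd characteristic would
follow if the factor $r(\sigma)$ could be removed from Theorem \ref{chains}. We
have not been able to do this. Nor do we know whether the hypothesis on $B'$ in
Theorem \ref{AR}~(ii) follows from the hypothesis on $B$.
\end{Remark}

\end{document}
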